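\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}

\renewcommand{\c}{{\mathbb C}}
\renewcommand{\r}{{\mathbb R}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\bq}{{\mathbf q}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}

\begin{document}

\title[Degrees of approximating Cremona transformations]
{The degree of Cremona transformations\\ that approximate a diffeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Let $a(x)$ be a complex polynomial with no zeros on $[-1,1]$. The formula
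$$
(x,\ y+iz)\mapsto \Bigl(x,\ \frac{a(x)}{\bar a(x)}\,(y+iz)\Bigr)
$$
rotates each parallel of the sphere $x^2+y^2+z^2=1$ through its own angle.
This map is birational, and both it and its inverse are regular at every real
point. In other words, it is an {\it algebraic automorphism} of the sphere.

More generally, let $R\subset\r^N$ be a compact, smooth, real algebraic surface
birational to $\p^2$ and let $\bq\subset R$ be a finite set. Write
$\aut(R,\bq)$ and $\diff(R,\bq)$ for the groups of algebraic automorphisms and of
$C^\infty$ diffeomorphisms that fix every point of $\bq$. Koll\'ar and Mangolte
proved that $\aut(R,\bq)$ is dense in $\diff(R,\bq)$ \cite[Thm.~4]{km}.

This paper asks how large the degree of an approximating automorphism has to be.
Fix a birational map $R\dasharrow\p^2$ and let $\deg\Phi$ be the degree of the
plane Cremona transformation that corresponds to $\Phi\in\aut(R)$. Another choice
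changes $\deg\Phi$ by a bounded factor. Fix also a finite atlas of analytic charts,
each of which extends to a neighborhood of its closure. Let $\|\ \|_k$ be the
supremum of the partial derivatives of order $\leq k$ in these charts, and set
$$
E_k(\phi,d):=\inf\bigl\{\|\Phi-\phi\|_k:\ \Phi\in\aut(R,\bq),\ \deg\Phi\leq d\bigr\}.
$$
The density theorem says that $E_k(\phi,d)\to0$, and its proof gives no rate.
Degrees multiply under composition, so the usual way of approximating flows by long
products of simple maps leads to degrees that are exponential in a power of the
inverse error. Our first result is that polynomial degree is enough.
We call a constant {\it absolute} if it depends on none of the data.

\begin{thm}\label{smooth.thm}
There is an absolute constant $c>0$ such that, for every $R$, $\bq$ and
$\phi\in\diff(R,\bq)$, there are $\Phi_d\in\aut(R,\bq)$ with $\deg\Phi_d\leq d$ and
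$$
\|\Phi_d-\phi\|_k=O(d^{-c})\qtq{for every $k$.}
$$
\end{thm}

Next we ask for the best exponent. For integers $r>k\geq0$, let $\ex(r,k)$ be the
supremum of all $a\geq 0$ such that $E_k(\phi,d)=O(d^{-a})$ for every $C^r$
diffeomorphism $\phi$ fixing $\bq$. For approximation by polynomials, Jackson's
theorem gives the exponent $r-k$. Cremona transformations of degree $d$ depend on
only $4d+6$ parameters \cite{bcm}, which suggests $(r-k)/2$ for our problem.
The true exponent is much smaller.

\begin{thm}\label{exponent.thm}
There are absolute constants $c,C,r_0>0$ such that, for all $R$, $\bq$, $r\geq r_0$
and $0\leq k<r$,
$$
c\,\frac{r-k}{r}\ \leq\ \ex(r,k)\ \leq\ C\,\frac{r-k}{k+\sqrt r}.
$$
The second inequality holds for every $r\geq1$.
\end{thm}

For $k\geq r/2$ this determines $\ex(r,k)$ up to an absolute factor.
For instance, $\ex(k+1,k)$ is of order $1/k$.

For analytic diffeomorphisms we can also follow the dependence on $k$.

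\begin{thm}\label{analytic.thm} Let $R$ and $\bq$ be as above.
\begin{enumerate}
\item Let $\phi\in\diff(R,\bq)$ be real analytic and $\gamma>0$. There is a $C$
such that, for all $k\geq1$ and $0<\epsilon\leq1$,
$$
E_k(\phi,d)\leq\epsilon\qtq{whenever}
\log d\geq C\bigl(k^{1+\gamma}+\log(1/\epsilon)\bigr).
$$
\item There are a real analytic $\phi\in\diff(R,\bq)$ and constants $c,C>0$ such
that, for all large $k$ and $d$,
$$
E_k\bigl(\phi,k^{ck}\bigr)\geq1\qtq{and}
E_0(\phi,d)\geq d^{-C\log d/\log\log d}.
$$
\end{enumerate}
\end{thm}

Thus $C^k$-approximation of analytic diffeomorphisms requires degree
$\exp(k^{1+o(1)})$ in general, and this degree suffices. Polynomials approximate
analytic functions exponentially fast, but here the rate in (\ref{smooth.thm})
cannot be improved beyond a quasi-polynomial one, even for analytic $\phi$.

\begin{say}[What is left open]
The two bounds in (\ref{exponent.thm}) do not match when $k$ is small compared with
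$r$. In particular, we do not decide whether $\ex(r,0)$ stays bounded as
$r\to\infty$, or whether (\ref{smooth.thm}) holds with every exponent $c$. We prove
no rate for $r<r_0$, and we do not know whether $k^{1+\gamma}$ in
(\ref{analytic.thm}.1) can be replaced by $k\log k$.
\end{say}

\begin{say}[History of related questions]
Density in the identity component for spheres and tori goes back to
Lukacki{\u\i}; see \cite{luk} and the account in \cite{km}. The case of all rational
surfaces and all mapping classes is \cite[Thm.~4]{km}, and we use that theorem to
reduce to diffeomorphisms near the identity. The rotations above were used in
\cite{hm} to prove $n$-transitivity; see \cite{bm} for other conic bundles.
Approximation by products of shears is the subject of Anders\'en--Lempert theory
\cite{al} and, for Hamiltonian maps, of \cite{tur,bt}. We know of no earlier
estimate for $E_k(\phi,d)$.

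Several of our tools are borrowed. The bracket identity in (\ref{decomp.prop}) is the
one behind the compatible pairs of \cite{kk}. Storing a function of two variables in
functions of one variable, by moving small cells apart, is the idea of Kolmogorov's
superposition theorem \cite{kolm}. The iteration is Newton's method with analytic
smoothing, as in the work of Moser and Zehnder \cite{zeh}. The factorization
(\ref{factor.prop}) is a quantitative form of the Noether--Castelnuovo algorithm
\cite{ac,bf}. Excluding short superpositions by counting jets and by metric entropy
goes back to Hilbert and Vitushkin \cite{vit}.
\end{say}

\begin{say}[Plan of the proofs]
In Section~\ref{sec.twist} we cut a piece of $R$ into strips of width $\delta$ and
expand a vector field to order $m$ across the strips. All strips can be handled
simultaneously by $O(m)$ maps of degree $\delta^{-O(1)}$. The error is about
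$\delta^m$ and the total degree is $\delta^{-O(m)}$, which is the source of the
polynomial bound. In Section~\ref{sec.newton} we pass from vector fields to
diffeomorphisms and prove that the stated degrees suffice.

In Section~\ref{sec.factor} we show that a Cremona transformation of degree $d$ has
at most $\log d/\log T$ de Jonqui\`eres factors with many more than $T$ base points.
The $j$-jet of such a factor has $O(j)$ parameters, while an arbitrary $j$-jet has
about $j^2$. In Section~\ref{sec.lower} this yields the lower bounds for
$E_k(\phi,d)$.
\end{say}

\section{Twisting maps and vector fields}\label{sec.twist}

\begin{say}[Conventions]\label{conv.say}
The letters $c,C$ denote positive constants that may change from line to line and may
depend on $R$. We work with a parameter $\Lambda$ that exceeds all such constants.
An exponent $O(1)$ of $\Lambda$ is always absolute.

Let $R_\sigma\subset\c^N$ be the set of points of the complexification of $R$ at
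distance $<\sigma$ from $R$. We fix a small $\sigma_0$ and use only
$\sigma\leq\sigma_0$. If $F$ is holomorphic on $R_\sigma$ with $|F|\leq1$, and
$|F|\leq\eta$ on $R$, then
$$
|F|\leq\eta^{1/2}\mbox{ on }R_{c\sigma}\qtq{and}
\|F\|_k\leq\eta^{1/2}\,k!\,(C/\sigma)^k.
\eqno{(\ref{conv.say}.1)}
$$
The first bound is the two constants theorem, applied to holomorphic discs whose real
diameter lies in $R$. The second follows by Cauchy's estimates.

A smooth function, map or vector field $F$ has {\it size} $\eta$ and {\it frequency}
$\lambda\geq 1$ if
$$
|\partial^\alpha F|\leq\eta\,\lambda^{|\alpha|}(|\alpha|!)^2\qtq{for all $\alpha$.}
$$
This is a Gevrey condition. All fixed cut-off functions below are chosen to have
finite size and frequency. If $G$ has size and frequency $\mu\geq1$, then $FG$ has
size $\eta\mu$ and frequency $\lambda+\mu$, and $F\circ G$ has size $\eta$ and
frequency $C\lambda\mu^2$, by the formulas of Leibniz and Fa\`a di Bruno.

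We say that $F$ is {\it tame} if its size and frequency are $\Lambda^{O(1)}$, and
{\it $\eta$-small} if $F/\eta$ is tame. Tameness is preserved by products,
compositions and derivatives, and by taking the reciprocal of a function of absolute
value $\geq\Lambda^{-O(1)}$.

The Fourier coefficients of a tame function on $S^1$ satisfy
$|c_l|\leq\Lambda^{O(1)}\exp\bigl(-|l|^{1/2}\Lambda^{-O(1)}\bigr)$.
So it is $e^{-\Lambda}$-close in $C^1$ to a trigonometric polynomial of degree
$\Lambda^{O(1)}$. Using Chebyshev series, the same holds for polynomials on $[-1,1]$.
\end{say}

\begin{say}[Twisting maps]\label{twist.say}
By \cite{bh}, $R$ is isomorphic either to $Q=S^1\times S^1$ or to the blow up of
$Q=S^2$ at a finite set $\bp$ of distinct real points. (For the torus,
$\bp=\emptyset$.) On the sphere set
$$
\pi_1=x,\quad w_1=y+iz,\qquad \pi_2=y,\quad w_2=x+iz,
$$
with axes chosen so that $x$ and $y$ do not vanish on $\bp$. On the torus
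$\bigl(|w_1|=|w_2|=1\bigr)\subset\c^2$ set
$$
\pi_1=w_2,\quad\pi_2=w_1,\qquad x=\re w_2,\quad y=\re w_1.
$$
In both cases $\pi_i$ maps $Q$ onto $B=[-1,1]$ or $B=S^1$. Its fibers are the circles
$|w_i|=\rho$, where $\rho^2=1-\pi_i^2$ on the sphere and $\rho=1$ on the torus.
Moreover $x=\re w_2$ is a function of $\pi_1$, and $y=\re w_1$ is a function of
$\pi_2$.

Let $a,b\colon B\to\c$ be smooth with $|a|>|b|\rho$. The {\it twisting map} of type
$i$ with {\it coefficients} $(a,b)$ preserves $\pi_i$ and acts on the fibers by the
M\"obius transformations
$$
w_i\mapsto w_i\,\frac{a+b\,\bar w_i}{\bar a+\bar b\,w_i}.
$$
Its inverse has coefficients $(\bar a,-b)$. If $a,b$ are (trigonometric) polynomials
of degree $\leq D$ and $(a,b)=(1,0)$ on $\pi_i(\bp)$, then the map lifts to an
element of $\aut(R)$ of degree $O(D)$.

Let $\xi_i$ be the rotation field, given by $\xi_i(\pi_i)=0$ and
$\xi_i(w_i)=\sqrt{-1}\,w_i$. For a real function $f$ on $B$, the time 1 flows of
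$$
f(\pi_i)\,\xi_i\qtq{and}f(\pi_1)\,y\,\xi_1
\eqno{(\ref{twist.say}.1)}
$$
are twisting maps. Their coefficients are $\bigl(e^{\sqrt{-1}f/2},0\bigr)$ and
$\bigl(\cosh(f\rho/2),\sqrt{-1}\,\rho^{-1}\sinh(f\rho/2)\bigr)$.
\end{say}

\begin{defn}\label{field.defn}
An {\it $\eta$-small twisting field} is a pull-back $W^*T$, where
\begin{enumerate}
\item $T$ is one of the fields (\ref{twist.say}.1), with $f$ $\eta$-small,
\item $W$ is a twisting map of type 2 with tame coefficients and
$|a|^2-|b|^2\rho^2\geq\Lambda^{-O(1)}$, and
\item $f=0$ and $(a,b)=(1,0)$ on fixed neighborhoods of the images of $\bp$.
\end{enumerate}
Such a field is $\eta$-small and vanishes near $\bp$. We view it as a field on $R$.
\end{defn}

\begin{lem}\label{flow.lem}
Let $X$ be an $\eta$-small twisting field, where $e^{-\Lambda}\leq\eta\leq\Lambda^{-C_0}$
for a sufficiently large absolute constant $C_0$. Then there is an $h\in\aut(R)$ of
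degree $\Lambda^{O(1)}$ such that $|h-\exp X|\leq e^{-\Lambda/2}$ on $R$. It extends
holomorphically to $R_{\Lambda^{-O(1)}}$, where $|h-\id|\leq\eta\Lambda^{O(1)}$.
\end{lem}

\begin{proof}
We have $\exp X=W^{-1}\circ\exp T\circ W$, and the coefficients of $\exp T$ differ
from $(1,0)$ by $\eta$-small functions. Replace the coefficients of $W$ and of
$\exp T$ by polynomials of degree $\Lambda^{O(1)}$ that are $Ce^{-\Lambda}$-close to
them in $C^1$. By Lagrange interpolation we may keep the value $(1,0)$ at the images
of $\bp$. This gives automorphisms $\tilde W,\tilde T$, and we set
$h=\tilde W^{-1}\tilde T\tilde W$. On $Q$ the maps $h$ and $\exp X$ are
$\Lambda^{O(1)}e^{-\Lambda}$-close in $C^1$. Since $h$ fixes $\bp$ and $\exp X$ is the
identity near $\bp$, their lifts to $R$ are $e^{-\Lambda/2}$-close in $C^0$.

By Markov's inequality, the supremum of a polynomial of degree $D$ at most doubles on
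the complex $c/D^2$-neighborhood of $B$. On $Q$ the denominators of
$\tilde W^{\pm1}$ have absolute value $\geq\Lambda^{-O(1)}$. Hence, on a complex
$\Lambda^{-O(1)}$-neighborhood of $Q$, the maps $\tilde W^{\pm1}$ are holomorphic with
derivatives $\leq\Lambda^{O(1)}$, and $|\tilde T-\id|\leq\eta\Lambda^{O(1)}$. So
$|h-\id|\leq\eta\Lambda^{O(1)}$ on a smaller neighborhood of the same kind. For
$p\in\bp$, the Schwarz lemma gives $|h(z)-z|\leq\eta\Lambda^{O(1)}|z-p|$. Thus $h$
changes the direction of $z-p$ by at most $\eta\Lambda^{O(1)}$, and the same bound
holds on the blow up.
\end{proof}

The next result is the main construction. The number of terms does not depend on the
frequency of $G$.

\begin{prop}\label{decomp.prop}
There are a nonempty open set $U\subset R$ and an analytic vector field $V$ without
zeros on $U$ with the following property. Let $1\leq m\leq\Lambda$, and let $G$ be a
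function of size $\eta$ and frequency $\Lambda$ with support in $U$. Then there are
$\eta^{1/3}$-small twisting fields $X_\nu,Y_\nu,Z_\nu$ such that
$$
\Bigl|\,GV-\sum_{\nu=1}^{40m}\bigl[X_\nu,[Y_\nu,Z_\nu]\bigr]\Bigr|\leq\eta\Lambda^{-m}.
$$
\end{prop}

\begin{proof}
{\it Coordinates.} Fix a small $\tau>0$. Let $J\subset B$ be the set $|y|<\tau$ for
the sphere, and its component containing $w_1=\sqrt{-1}$ for the torus. On
$\pi_2^{-1}(J)$ we use coordinates $(s,y)\in\r\p^1\times J$, where
$$
w_2=\rho(y)\frac{1+is}{1-is},\qtq{so that}x=\rho(y)\frac{1-s^2}{1+s^2}.
$$
Near $(s,y)=(1,0)$ we can solve for $s=S(x,y)$ and write $\im w_1=\zeta(x,y)$, where
$S,\zeta$ are analytic, $\partial_xS(0,0)=-1$ and $\zeta(0,0)=1$. Choose $\tau$ so
that the following hold.
\begin{itemize}
\item $|\partial_xS+1|<1/100$ and $\zeta>1/2$ for $|x|,|y|\leq3\tau$.
\item On $\pi_2^{-1}(J)$, the inequality $|x|\leq\tau$ implies $|s|\leq2$.
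\item $|x|,|y|>2\tau$ on $\bp$.
\end{itemize}
Set $U=\bigl(|s-1|<\tau/4,\ |y|<\tau/4\bigr)$ and $V=(\im w_1)\,\xi_2$.

Fix three cut-off functions with values in $[0,1]$. The function $\kappa(x)$ is
supported in $|x|<\tau$ and equals 1 for $|x|\leq\tau/2$, hence on $U$. The function
$\omega(y)$ is supported in $J$ and equals 1 for $|y|\leq\tau/2$. The function $\beta$
is supported in $[-1,1]$ and $\sum_{l\in\mathbb Z}\beta(t-l)=1$.

{\it Moving the strips apart.} Put $\delta=\Lambda^{-4}$ and $y_l=l\delta$. We
consider only those $l$ with $|y_l|\leq\tau/3$, and treat each residue class
$\mathcal L$ modulo 10 separately. Fix a function $\varsigma$ such that
$\varsigma(t+10)=\varsigma(t)+10$ and $\varsigma=l$ on $[l-1,l+1]$ for $l$ in this
class. Let $W$ be the identity outside $\pi_2^{-1}(J)$, and let it act over $J$ by
$$
s\mapsto(1-\omega)\,s+\omega\cdot\Bigl(S\bigl(\delta\varsigma(y/\delta),y\bigr)+\delta(s-1)\Bigr).
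$$
Write this as $s\mapsto a's+b'$. Then $W$ is the twisting map of type 2 with
$2a=1+a'+ib'$ and $2b\rho=1-a'+ib'$. These coefficients are tame and
$|a|^2-|b|^2\rho^2=a'\geq\delta$.

Set $u=x\circ W$. On the strip $|y-y_l|\leq\delta$, $|s|\leq2$, where
$l\in\mathcal L$, write $u=y_l+\delta t$. Then
$$
s=s_l(t,y):=1+\delta^{-1}\bigl(S(y_l+\delta t,y)-S(y_l,y)\bigr).
$$
The functions $s_l$ are holomorphic and bounded on a fixed complex neighborhood of
$\bigl(|t|\leq5,\ |y|\leq\tau\bigr)$, uniformly in $l$ and $\delta$, and
$|s_l-1+t|\leq|t|/100$. In particular $|t|\leq4$ on the strip, so $u$ takes disjoint
sets of values on different strips. The function
$$
G_l(t,y):=G\bigl(s_l(t,y),y\bigr)/\zeta(y_l+\delta t,y)
$$
has size $C\eta$ and frequency $C\Lambda$, and it vanishes for $|t|\geq1$.

{\it Taylor expansion.} For $0\leq i<m$ define
$$
F_i(u)=\sum_{l\in\mathcal L}\frac{\delta^i}{i!}\,
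\partial_y^iG_l\Bigl(\frac{u-y_l}{\delta},y_l\Bigr),\qquad
\chi_i(y)=\sum_{l\in\mathcal L}\beta\Bigl(\frac y\delta-l\Bigr)\Bigl(\frac y\delta-l\Bigr)^i.
$$
In each sum the terms have disjoint supports, contained in $(-\tau,\tau)$. Since
$i\leq\Lambda$, the $\chi_i$ are tame, uniformly in $i$. The $F_i$ are uniformly
$\eta$-small, because $(i+j)!\leq2^{i+j}i!\,j!$ gives
$$
\frac{\delta^i}{i!}\bigl|\partial_t^j\partial_y^iG_l\bigr|
\leq C\eta\,(C\Lambda i\delta)^i(C\Lambda)^j(j!)^2\leq C\eta\,(C\Lambda)^j(j!)^2.
$$
A point where $\kappa(x)\chi_i(y)\neq0$ lies in one of the strips, say the $l$-th, and
only the $l$-th term contributes to $F_i(u)$ there. Taylor's formula for $G_l$ in the
variable $y$, together with $\kappa G=G$, shows that
$$
\Bigl|\,G\sum_{l\in\mathcal L}\beta\Bigl(\frac y\delta-l\Bigr)
-\sum_{i<m}\kappa(x)\chi_i(y)F_i(u)\zeta(u,y)\Bigr|
\leq C\eta\,(C\Lambda m\delta)^m.
$$
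After summing over the ten classes and multiplying by $V$, the error is at most
$\eta\Lambda^{-m}$. It remains to write each
$\kappa(x)\chi_i(y)F_i(u)\zeta(u,y)V$ as a sum of four brackets.

{\it Brackets.} If $Z(y)=0$ then, for any vector field $X$,
$$
[X,yZ]-[yX,Z]=X(y)\,Z.
$$
Take $X=\kappa(x)\xi_1$, $Y=W^*\bigl(F_i(x)\xi_1\bigr)$ and $Z=\chi_i(y)\xi_2$.
Applying the identity twice, we get
$$
X(y)Y(y)Z=\bigl[X,[Y,y^2Z]\bigr]-\bigl[X,[yY,yZ]\bigr]
-\bigl[yX,[Y,yZ]\bigr]+\bigl[yX,[yY,Z]\bigr].
$$
Since $W$ preserves $y$, we have $yY=W^*\bigl(F_i(x)y\xi_1\bigr)$, so all the entries
are twisting fields. Also $X(y)=-\kappa(x)\im w_1$, and $Y(y)=-F_i(u)\zeta(u,y)$ on
the strips. Thus the left side is the required field. Finally, multiply $X,Z$ by
$\eta^{1/3}$ and $Y$ by $\eta^{-2/3}$.
\end{proof}

\begin{say}[Covering $R$]\label{cover.say}
There are $g_1,\dots,g_6\in\aut(R)$ such that the fields $(g_i)_*V$, defined on
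$g_i(U)$, span every tangent plane of $R$. Indeed, $R$ is covered by the interiors of
three closed discs. Each of them is carried by a diffeomorphism of $R$ onto a small
round disc in $U$, in coordinates where $V$ is constant. Following this by a quarter
turn of the small disc gives a second diffeomorphism. The two pull-backs of $V$ are
independent on the original disc. By \cite[Thm.~4]{km} the same is achieved by
automorphisms.

Using a partition of unity, every vector field $v$ can therefore be written as
$v=\sum_{i=1}^6(g_i)_*(G_iV)$ with $G_i$ supported in $U$. If $v$ has size $\eta$ and
frequency $\lambda$, then the $G_i$ have size $C\eta$ and frequency $C\lambda$.
\end{say}

\section{Diffeomorphisms near the identity}\label{sec.newton}

We need product formulas of high order whose length is linear in the number of terms.

\begin{lem}\label{product.lem}
For every $p$ there is an $\ell_p$ with the following property. Let
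$v=\sum_{\nu=1}^q\bigl[X_\nu,[Y_\nu,Z_\nu]\bigr]$, where all $3q$ vector fields have
$C^{p+2}$-norm $\leq\epsilon\leq1/q$. Then $\exp v$ is uniformly within
$C(q\epsilon)^{p+1}$ of a product of at most $\ell_pq$ flows $\exp(tX)$, where $X$ is
one of these fields and $|t|\leq\ell_p$. Here $C$ depends only on $p$ and $R$.
\end{lem}

\begin{proof}
First treat the $3q$ fields as free noncommuting variables, and compute modulo terms
of degree $>p$. Let $v_\nu$ be the $\nu$-th bracket and, following \cite{suz,yos}, put
$$
S_2(t)=e^{tv_1/2}\cdots e^{tv_q/2}e^{tv_q/2}\cdots e^{tv_1/2},\qquad
S_{2i+2}(t)=S_{2i}(at)S_{2i}(bt)S_{2i}(at),
$$
where $2a+b=1$ and $2a^{2i+1}+b^{2i+1}=0$. Each $\log S_{2i}(t)$ is odd in $t$, and by
induction it equals $tv+O(t^{2i+1})$. So $e^v$ is congruent to a product of at most
$2\cdot3^pq$ factors $e^{tv_\nu}$, with $t$ bounded in terms of $p$. The free nilpotent
Lie group of class $p$ on $X,Y,Z$ is generated by the three corresponding
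one-parameter subgroups. Hence $e^{[X,[Y,Z]]}$ is congruent to a fixed finite product
of their elements. Substituting $tX_\nu,Y_\nu,Z_\nu$ gives the required formal
identity.

For an actual vector field $X$ and a function $f$, the difference between
$f\circ\exp X$ and $\sum_{i\leq j}X^if/i!$ is at most $\sup|X^{j+1}f|$. Apply this to
the factors of the product one at a time, stopping at total degree $p$. Composition
with a flow does not change the supremum of a remainder. So the remainders add up to
at most $C(q\epsilon)^{p+1}$ when $f$ is a coordinate function. The same bound holds
for the expansion of $f\circ\exp v$, and the terms of degree $\leq p$ agree.
\end{proof}

\begin{prop}[The Newton step]\label{step.prop}
There is an absolute constant $A\geq2$ with the following property. For every
$P\geq2$ there are $C_P\geq 20$, depending only on $P$, and $\lambda_P$, depending on
$P$ and $R$, such that the following holds for $\lambda\geq\lambda_P$ and
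$n\geq C_P\log\lambda$.

Let $f\colon R\to R$ extend holomorphically to $R_{1/\lambda}$, with
$|f-\id|\leq e^{-n}$ there. Then there is an $h\in\aut(R)$ such that
\begin{enumerate}
\item $\log\deg h\leq C_Pn$,
\item $|f\circ h-\id|\leq e^{-Pn}$ on $R$, and
\item $h$ is holomorphic on $R_{(\lambda n)^{-A}}$, and $|h-\id|\leq e^{-n/10}$ there.
\end{enumerate}
\end{prop}

\begin{proof}
Set $\Lambda=\lambda n$. By the choice of $\lambda_P$ we may assume that $\Lambda$, $\lambda$
and $n$ exceed any constant depending on $P$ and $R$. By the choice of $C_P$ we may
assume that $e^n$ exceeds any given power of $\Lambda$ whose exponent depends only
on $P$.

Put $f_0=f$. Suppose that $|f_i-\id|\leq\eta_i$ on $R_\sigma$. Let $v_i(z)$ be the
orthogonal projection of $z-f_i(z)$ to $T_zR$, extended holomorphically. Then
$|v_i|\leq C\eta_i$, and the normal component of $z-f_i(z)$ is $O(\eta_i^2)$. By
Cauchy's estimates, $f_{i+1}=f_i\circ\exp v_i$ satisfies
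$$
|f_{i+1}-\id|\leq C\eta_i^2/\sigma\leq\eta_i^{3/2}\qtq{on $R_{\sigma/4}$.}
$$
After $O(\log P)$ steps the error is below $e^{-(P+1)n}$. All these maps are
2-Lipschitz on $R$. It is therefore enough to approximate each flow $\exp v$, for
$v=v_i$, within $O(e^{-(P+1)n})$, by an automorphism that satisfies (1), and (3) with
$e^{-n/5}$ in place of $e^{-n/10}$.

The functions $G_i$ that (\ref{cover.say}) attaches to $v$ have size $\eta=Ce^{-n}$
and frequency $\leq\Lambda$. Apply (\ref{decomp.prop}) to each of them with
$m=\lceil Pn/\log\Lambda\rceil\leq\Lambda$. Up to an error $O(e^{-(P+1)n})$, this
writes $v$ as a sum of $q=240m$ triple brackets of $\eta^{1/3}$-small twisting fields,
transported by the $g_i$. By Gronwall's inequality the flows also differ by
$O(e^{-(P+1)n})$.

Take $p=\lceil4P+4\rceil$. The $C^{p+2}$-norms of the twisting fields are at most
$\epsilon=\eta^{1/3}\Lambda^{O(p)}$, and $q\epsilon\leq e^{-n/4}$. By
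(\ref{product.lem}), $\exp v$ is within $O(e^{-(P+1)n})$ of a product of at most
$\ell_pq$ flows of such fields. Replace each flow by the automorphism given by
(\ref{flow.lem}). The flows are $(1+C\epsilon)$-Lipschitz for the Riemannian
distance, so this changes the product by $O(qe^{-\Lambda/2})$, which is negligible.

The logarithm of the degree of the product is at most $\ell_pq\cdot O(\log\Lambda)$,
and $m\log\Lambda\leq(P+1)n$. This proves (1). Each factor is holomorphic on
$R_{2\sigma}$ with $\sigma=\Lambda^{-O(1)}$. The distances by which the factors move
points add up to at most $e^{-n/5}$, which is much smaller than $\sigma$. This
proves (3).
\end{proof}

\begin{say}[Analytic smoothing]\label{smoothing.say}
Let $\psi\colon R\to R$ be of class $C^r$, $r\geq1$. For all large $\mu$ there is an
analytic map $\psi_\mu\colon R\to R$ that extends to a holomorphic map
$R_{1/\mu}\to R_{\sigma_0}$ and satisfies
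$$
\|\psi_\mu-\psi\|_k\leq C\mu^{k-r}\qtq{for $0\leq k\leq r$.}
\eqno{(\ref{smoothing.say}.1)}
$$
The constant and the lower bound on $\mu$ depend only on $R$, $r$ and $\|\psi\|_r$.
This is the usual Jackson smoothing \cite{zeh}. One extends $\psi$ to a compactly
supported map on $\r^N$, convolves at scale $1/\mu$ with a kernel whose Fourier
transform is smooth, compactly supported and equal to 1 near 0, and composes with the
nearest point retraction $\varpi$ onto $R$.

Let $m_\psi(n)$ be the least positive integer $m$ for which $\psi$ is uniformly within
$e^{-n}$ of an analytic map $R\to R$ that extends to a holomorphic map
$R_{e^{-m}}\to R_{\sigma_0}$. Then $m_\psi(n)\leq n/r+C$, and $m_\psi$ is bounded if
$\psi$ is analytic.
\end{say}

\begin{prop}\label{iteration.prop}
Let $P\geq4A^2$. There are $r_1$ and $C_1$ depending only on $P$, a number $n_0$, and
a $C^{r_1}$-open neighborhood $\mathcal U$ of the identity with the following
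property. Put $n_j=P^jn_0$. For every $\psi\in\mathcal U$ there are
$\Phi_j\in\aut(R)$ such that
\begin{enumerate}
\item $\log\deg\Phi_j\leq C_1n_j$,
\item $|\psi\circ\Phi_j-\id|\leq e^{-n_j}$ on $R$, and
\item $\Phi_j$ extends to a holomorphic map $R_{1/\lambda_j}\to R_{\sigma_0}$, where
$\lambda_0$ and $C_2$ do not depend on $\psi$ and
$$
\log\lambda_{j+1}=A\bigl(\log\lambda_j+m_\psi(2n_{j+1})+\log n_j+C_2\bigr).
$$
\end{enumerate}
Moreover, for all $j$ and $k$,
$$
\|\Phi_j-\psi^{-1}\|_k\leq C\sum_{i\geq j}k!\,(C\lambda_{i+1})^ke^{-n_i/2}.
\eqno{(\ref{iteration.prop}.4)}
$$
\end{prop}

\begin{proof}
Take $C_1=C_{6P}$, $r_1=\lceil18PC_1\rceil$, and $\lambda_0$ larger than
$1/\sigma_0$ and than the threshold of (\ref{step.prop}) for $6P$. Let $\mathcal U$
consist of the diffeomorphisms with $\|\psi\|_{r_1}<\|\id\|_{r_1}+1$ and
$|\psi-\id|<e^{-n_0}$. For large $n_0$ they are uniformly close to the identity in
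$C^1$, and $m_j:=m_\psi(2n_{j+1})\leq2Pn_j/r_1+C$ uniformly on $\mathcal U$.

Define $\lambda_j$ by the recursion in (3). Put $t_j=(\log\lambda_j)/n_j$ and
$s_j=(m_j+\log n_j+C_2)/n_j$. If $n_0$ is large then $t_0$ and all $s_j$ are at most
$3P/r_1$. Since $t_{j+1}=(A/P)(t_j+s_j)$, the same holds for all $t_j$. Thus
$\lambda:=\lambda_je^{m_j+C_2}$ satisfies $n_j/3\geq C_1\log\lambda$.

Start with $\Phi_0=\id$ and suppose that $\Phi_j$ is given. Let $\psi'$ be an analytic
map as in the definition of $m_j$. By Cauchy's estimates, $\Phi_j$ maps
$R_{ce^{-m_j}/\lambda_j}$ into $R_{e^{-m_j}}$. Hence $f=\psi'\circ\Phi_j$ is
holomorphic and bounded there, and $|f-\id|\leq2e^{-n_j}$ on $R$. For a suitable
$C_2$, (\ref{conv.say}.1) gives $|f-\id|\leq e^{-n_j/3}$ on $R_{1/\lambda}$.

Apply (\ref{step.prop}) with $n_j/3$ and $6P$ in place of $n$ and $P$, and set
$\Phi_{j+1}=\Phi_j\circ h$. Then (1) holds, and
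$|\psi\circ\Phi_{j+1}-\id|\leq2e^{-2n_{j+1}}$, which gives (2). The map $h$ sends
$R_{1/\lambda_{j+1}}$ into $R_{1/\lambda_j}$, which gives (3).

By (2), $|\Phi_i-\psi^{-1}|\leq Ce^{-n_i}$ on $R$. Apply (\ref{conv.say}.1) to
$\Phi_{i+1}-\Phi_i$ and sum over $i\geq j$ to get (\ref{iteration.prop}.4).
\end{proof}

\begin{say}[Marked points]\label{marked.say}
There is an analytic family $g_t\in\aut(R)$ of bounded degree, parametrized by a ball
in $\r^{2|\bq|}$, such that $g_0=\id$ and $t\mapsto(g_t(q))_{q\in\bq}$ is a local
diffeomorphism at $0$.

To see this, start with the twisting maps with coefficients $(1+\sqrt{-1}\,tf,0)$,
where $f\neq0$ is a real polynomial vanishing on $\pi_1(\bp)$. Their derivative at
$t=0$ is a nonzero vector field $X$. The vectors $(g_*X(q))_{q\in\bq}$ span
$\bigoplus_qT_qR$ as $g$ runs through $\diff(R)$. By \cite[Thm.~4]{km} they already do
so for $g\in\aut(R)$. Now compose $2|\bq|$ suitable conjugates of the family.

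Consequently, if $\Phi\in\aut(R)$ is close to a map $\phi$ that fixes $\bq$, then
$g_t^{-1}\circ\Phi\in\aut(R,\bq)$ for some $t$ with $|t|\leq C\|\Phi-\phi\|_0$. This
multiplies the degree by a bounded factor.
\end{say}

\begin{say}[Proof of the first inequality in (\ref{exponent.thm})]\label{upper.pf}
Take $P=4A^2$ in (\ref{iteration.prop}) and $r_0=r_1+1$. Let $\phi$ be a $C^r$
diffeomorphism, $r\geq r_0$. By \cite[Thm.~4]{km} and the density of smooth maps, we
can write $\phi=\psi^{-1}\circ\Phi'$ with $\Phi'\in\aut(R)$ and $\psi\in\mathcal U$.
For fixed $k$, neither composition with $\Phi'$ nor the correction (\ref{marked.say})
changes the rate. So it suffices to approximate $\psi^{-1}$ by elements of $\aut(R)$.

For large $\mu$ we have $\psi_\mu\in\mathcal U$. The $\psi_\mu$ are bounded in $C^r$
and $k<r$, hence $\|\psi_\mu^{-1}-\psi^{-1}\|_k=O(\mu^{k-r})$. Moreover, uniformly in
$\mu$,
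$$
m_{\psi_\mu}(n)\leq\min(\log\mu,\ n/r)+O(1)\leq\sqrt{(n\log\mu)/r}+O(1).
$$
Apply (\ref{iteration.prop}) to $\psi_\mu$. Since $A/\sqrt P=1/2$, the numbers
$u_j=(\log\lambda_j)/\sqrt{n_j}$ satisfy
$u_{j+1}\leq u_j/2+A\sqrt{(2\log\mu)/r}+O(1)$. For large $\mu$ it follows that
$$
\log\lambda_j\leq3A\sqrt{(n_j\log\mu)/r}\qtq{for all $j$.}
$$
Let $j$ be the first index with $n_j\geq144A^2Pr\log\mu$. Then
$k\log\lambda_{i+1}\leq n_i/4$ for all $i\geq j$. By (\ref{iteration.prop}.4),
$$
\|\Phi_j-\psi_\mu^{-1}\|_k=O(e^{-n_j/4})=O(\mu^{-r}).
$$
On the other hand, $\log\deg\Phi_j\leq C_3r\log\mu$ with the absolute constant
$C_3=144A^2P^2C_1$. Taking $\mu=d^{1/(C_3r)}$ gives
$E_k(\phi,d)=O\bigl(d^{-(r-k)/(C_3r)}\bigr)$.\qed
\end{say}

\begin{say}[Proof of (\ref{smooth.thm})]
Using (\ref{upper.pf}) with $r=r_0+2k$, we get $E_k(\phi,d)=O(d^{-1/(2C_3)})$ for
each $k$. Put $c=1/(3C_3)$. If $k(d)\to\infty$ slowly enough, then
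$E_{k(d)}(\phi,d)<d^{-c}$ for all large $d$. Choose $\Phi_d$ accordingly.\qed
\end{say}

\begin{say}[Proof of (\ref{analytic.thm}.1)]
Choose $P\geq4A^2$ so large that $\theta=\log A/\log P$ satisfies
$1/(1-\theta)\leq1+\gamma$. Write $\phi=\psi^{-1}\circ\Phi'$ as before, and apply
(\ref{iteration.prop}) to $\psi$. Now $m_\psi$ is bounded, so
$\log\lambda_j=O(A^j)=O(n_j^\theta)$.

Composition with $\Phi'$ multiplies $C^k$-norms by at most $k!\,C^k$. The correction
(\ref{marked.say}) changes $\Phi_j\circ\Phi'$ by $O(e^{-n_j})$ on $R_{c/\lambda_j}$,
hence by at most $Ck!\,(C\lambda_j)^ke^{-n_j}$ in $C^k$. Together with
(\ref{iteration.prop}.4), this bounds the total error by
$$
\sum_{i\geq j}\exp\bigl(-n_i/2+Ck\log(2k)+Ckn_i^\theta\bigr).
$$
This is at most $\epsilon$ as soon as
$n_j\geq C'\bigl(k^{1+\gamma}+\log(1/\epsilon)\bigr)$ for a suitable $C'$. Take the
first such $j$ and use (\ref{iteration.prop}.1).\qed
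\end{say}

\section{Factorization of Cremona transformations}\label{sec.factor}

In this section we work over $\c$, and all constants are absolute.

\begin{say}[Homaloidal types]\label{types.say}
The {\it type} of a plane Cremona transformation consists of its degree $e$ and the
multiplicities $m_i$ of its (possibly infinitely near) base points. We have
$$
\sum m_i=3e-3\qtq{and}\sum m_i^2=e^2-1.
$$
If $e>1$, the three largest multiplicities add up to more than $e$; this is Noether's
inequality \cite[2.6.4]{ac}.

Every transformation is a limit of transformations of the same type whose base points
are distinct and in general position, in the sense that the defining forms converge
\cite{bcm}. Here is the reason. The blow ups of $\p^2$ at $p$ ordered, possibly
infinitely near, points form a smooth family over an irreducible base. On the member
that resolves the given map, the pull-back of $\mathcal O(1)$ has no higher
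cohomology. So its three sections extend to the nearby members, where they still have
no common zero and define a birational morphism.

The general transformations of a given type with $p$ base points are parametrized by
$2p+9$ variables, namely the coordinates of the points and the entries of a
$3\times3$ matrix. By Cramer's rule, the coefficients of the defining forms can be
taken to be polynomials of degree $\leq(2e)^C$ in these variables.
\end{say}

Let $(x,y)$ be affine coordinates on $\p^2$.

\begin{prop}\label{factor.prop}
Let $d,T\geq2$ and $L=1+\log d/\log T$. Every Cremona transformation of degree
$\leq d$ is a limit of transformations of the form
$$
A_s\circ J_s\circ A_{s-1}\circ\cdots\circ J_1\circ A_0\qtq{with $s\leq L$,}
$$
where the $J_i$ preserve the coordinate $x$, the $A_i$ have degree $\leq d^2$, and
the $A_i$ together have at most $CTL$ base points.
\end{prop}

\begin{proof}
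We may assume that the base points are general. They remain general after any finite
sequence of quadratic transformations centered at three of them. We keep points of
multiplicity 0 in the list. Recall that a quadratic transformation centered at points
of multiplicities $m,m',m''$ subtracts $m+m'+m''-e$ from the degree $e$ and from
these three multiplicities.

We claim that a transformation $g$ of degree $e\geq2$ factors as
$$
g=g''\circ J\circ K,\qquad e'':=\deg g''\leq e/2,
\eqno{(\ref{factor.prop}.1)}
$$
where $K$ has at most $28^2$ base points, and $J$ maps a pencil of lines to a pencil
of lines and has at most $12e/e''+3$ base points.

As long as the degree exceeds $e/2$ and the third largest multiplicity exceeds $e/28$,
apply the quadratic transformation centered at the three points of largest
multiplicity. The degree drops and no multiplicity increases. So only points of
initial multiplicity $>e/28$ are used, and there are fewer than $28^2$ of them. Let $K$
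be the composite. If the resulting degree $e'$ is at most $e/2$, take $J=\id$.

Otherwise the new multiplicities $m_0\geq m_1\geq m_2\geq\cdots$ satisfy
$1\leq m_2\leq e/28$. Using $m_0+m_1\leq e'$, we get
$$
e'^2-1\leq m_0^2+m_1^2+3e'm_2\leq e'^2-2m_0m_1+3e'm_2.
$$
Since $m_0>e'/3$, this gives $m_1\leq6m_2$. By Noether's inequality,
$$
b:=e'-m_0<m_1+m_2\leq7m_2\leq e/4.
$$

Now keep the point $p_0$ of multiplicity $m_0$, and let $m_1\geq m_2$ always denote the
two largest multiplicities at the other points. As long as $m_1+m_2>b$, apply the
quadratic transformation centered at $p_0$ and these two points. This preserves the
difference $b$ between the degree and $m_0$, and replaces $(m_1,m_2)$ by
$(b-m_2,b-m_1)$. Let $J$ be the composite.

Initially, at most $6e/b$ points other than $p_0$ have multiplicity $>b/2$. A step with
$m_2>b/2$ lowers their number by 2. After a step with $m_2\leq b/2$, the two largest
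multiplicities are $b-m_2$ and a number $\leq m_2$, so the process stops. Hence there
are at most $3e/b+1$ steps.

At the end, $m_0+m_1+m_2\leq e''$. If $e''>1$, Noether's inequality forces
$m_0\leq m_1\leq b$. In every case $e''\leq2b\leq e/2$. Thus $J$ has at most
$6e/b+3\leq12e/e''+3$ base points, and the claim is proved.

Repeat (\ref{factor.prop}.1) until the degree is 1. The ratios $\varrho=e/e''$ are
$\geq2$ and their product is at most $d$. At most $\log d/\log T$ of them exceed $T$.
The corresponding factors $J$ will be the $J_i$, after linear changes of coordinates
on both sides. Merge the factors between them into the $A_i$. Up to linear maps, each
$A_i$ is a quotient of two transformations of degree $\leq d$, so $\deg A_i\leq d^2$.

The number of base points is subadditive under composition. A round with $\varrho>T$
contributes at most $28^2$ base points to the $A_i$. A round with $\varrho\leq T$
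contributes at most $C\varrho\leq C'T\log\varrho/\log T$. The total is at most $C''TL$.
\end{proof}

\begin{prop}\label{jets.prop}
Let $d,T,j\geq2$, $1\leq M\leq T$ and $L=1+\log d/\log T$. Fix a rational function $H$
on $\p^2$ of degree $\leq d$. Let $g$ be a Cremona transformation of degree $\leq d$
and let $z_1,\dots,z_M\in\c^2$ be points where $H\circ g$ is regular. Form the vector of
all Taylor coefficients of $H\circ g$ of orders $1,\dots,j$ at these points.

All such vectors lie in one algebraic set $\mathcal Y$, whose dimension $D$ and degree
$\Delta$ (the sum of the degrees of its components) satisfy
$$
D\leq CL(T+Mj),\qquad\log\Delta\leq CL\bigl(T\log(djT)+Mj\log(jL)\bigr).
$$
\end{prop}

\begin{proof}
Since $\mathcal Y$ is to be closed, we may assume that $g$ is factored as in
(\ref{factor.prop}), and that all factors and $H$ are regular and finite at the
successive images of the $z_i$. There are at most $d^{CTL}$ choices for $s$ and the
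types of the $A_i$. Fix one. All jets below are taken without their constant terms.
The $j$-jet of the composite is a polynomial in the $j$-jets of the factors, of degree
$\leq j$ in each.

As a first group of variables, take the parameters (\ref{types.say}) of the $A_i$ and
the coordinates of the points at which the $A_i$ and $H$ are expanded. We treat these
points as independent. There are $D_1\leq CTL$ such variables. The jets of the $A_i$
and of $H$ are rational functions of them of degree $\leq(dj)^C$. Special $A_i$ are
covered by passing to the closure.

In translated coordinates, each germ of a $J_i$ has the form
$$
(x,y)\mapsto\Bigl(x,\ \frac{a(x)y+b(x)}{1+c(x)y}\Bigr)
$$
with power series $a,b,c$ and $b(0)=0$. Its $j$-jet is a polynomial of degree
$\leq j+1$ in at most $3(j+1)$ of their coefficients. These form the second group, of
$D_2\leq CMLj$ variables.

After passing to a common denominator, our vector is given by polynomials of degree
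$\leq e_1=(djT)^C$ in the first group and $\leq e_2=(jL)^C$ in the second. The closure
of the image is thus a linear projection of the Segre--Veronese embedding of
$\p^{D_1}\times\p^{D_2}$. Its dimension is at most $D_1+D_2$, and its degree is at most
$2^{D_1+D_2}e_1^{D_1}e_2^{D_2}$. Take the union over all choices of types.
\end{proof}

\begin{cor}\label{volume.cor}
Let $\mathcal Y'\subset\c^n$ be the image of $\mathcal Y$ under an affine map, and let
$0<\theta\leq1\leq K$. The set of points of $[-K,K]^n$ within distance $\theta$ of
$\mathcal Y'$, in the maximum norm, has volume at most
$$
\Delta\,\bigl(5K\sqrt n/\theta\bigr)^{2D}(4\theta)^n.
$$
\end{cor}

\begin{proof}
Affine maps increase neither dimension nor degree. Consider a component of the closure
of $\mathcal Y'$, of dimension $D'$ and degree $\Delta'$. Its volume in a Euclidean
ball of radius $t$ is at most $\Delta'$ times the volume of a ball of radius $t$ in
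$\c^{D'}$. If the center lies on the component, its volume is at least that of such a
ball. (These are Lelong's inequalities \cite[\S15]{chirka}.) Hence a
$\theta$-separated subset of $\mathcal Y'$ in the ball of radius $(K+1)\sqrt n$ has at
most $\Delta(5K\sqrt n/\theta)^{2D}$ elements. Take a maximal such subset. Every point
under consideration is within $2\theta$ of one of its elements.
\end{proof}

\section{Jets and lower bounds}\label{sec.lower}

A rational function that is small on a square can have large derivatives, but not at
every point.

\begin{lem}\label{point.lem}
Let $\Sigma\subset\r^2$ be a fixed closed square. There is a $c>0$ with the following
property. Let $q\neq0$ be a polynomial of degree $\leq e$, where $e\geq 1$. Every $c/e^2$-dense
subset of $\Sigma$ contains a point $\zeta$ such that
$$
\bigl|\partial^\alpha(p/q)(\zeta)\bigr|\leq4\epsilon\,\alpha!\,(e^2/c)^{|\alpha|}
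$$
for all $\alpha$ and all polynomials $p$ of degree $\leq e$ with $|p|\leq\epsilon|q|$
on $\Sigma$.
\end{lem}

\begin{proof}
Normalize $\max_\Sigma|q|=1$, and choose $\zeta$ within $c/e^2$ of a point where the
maximum is attained. Markov's inequality gives
$|\partial^\alpha q|\leq(Ce^2)^{|\alpha|}$ and
$|\partial^\alpha p|\leq\epsilon(Ce^2)^{|\alpha|}$ on $\Sigma$. So $|q|\geq1/2$ and
$|p|\leq2\epsilon$ on the complex polydisc of radius $c/e^2$ around $\zeta$. Apply
Cauchy's estimates.
\end{proof}

The fixed map $R\dasharrow\p^2$ gives coordinates $(x,y)$ on a nonempty open subset of
$R\setminus\bq$. We call them {\it birational coordinates}, and may assume that their
range contains the closed unit square.

\begin{say}[Proof of the second inequality in (\ref{exponent.thm})]\label{lower.pf}
Let $\Gamma$ be a large absolute integer, and let $j\geq\max(k,\Gamma)$. Put
$$
a=\frac{2\Gamma(r-k)}{j}+2(j-k).
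$$
We first show that, for every $C^r$-neighborhood $\mathcal V$ of the identity in
$\diff(R,\bq)$,
$$
\sup_{\phi\in\mathcal V}E_k(\phi,d)\geq c\,d^{-a}\qtq{for all large $d$.}
\eqno{(\ref{lower.pf}.1)}
$$
Here $c$ and the constants implied by $O(\ )$ may depend on $R,r,j$ and $\mathcal V$.

{\it The test maps.} Let $m=\lceil d^{\Gamma/(2j)}\rceil$, $\delta=1/m$ and $M=2m^2$.
Cut the unit square into $m^2$ cells of side $\delta$, and use rescaled coordinates
$Z\in[0,1]^2$ on each cell. Fix two disjoint closed squares
$\Sigma',\Sigma''\subset(0,1)^2$. Fix a smooth function $\beta$ with compact support
in $(0,1)^2$ that equals 1 near $\Sigma'$ and 0 near $\Sigma''$.

For every cell choose a polynomial $P(Z)$ of degree $\leq j$ without constant term,
with coefficients in $[-1,1]$. The collection $\mathbf P$ of these polynomials is a
point of $[-1,1]^n$, where $Mj^2/4\leq n\leq Mj^2$. Define $\phi_{\mathbf P}$ on each
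cell by
$$
(x,y)\mapsto\bigl(x+\tau\delta^r\beta(Z)P(Z),\ y\bigr),
$$
and as the identity elsewhere. For a small $\tau>0$ independent of $d$, all these maps
lie in $\mathcal V$.

{\it Recovering $\mathbf P$ from jets.} Suppose that $\deg\Phi\leq d$ and that
$\|\Phi-\phi_{\mathbf P}\|_k\leq\epsilon$ is small. On a cell, consider
$$
f=(x\circ\Phi-x\circ\phi_{\mathbf P})/(\tau\delta^r)
$$
as a function of $Z$. Its derivatives of order $k$ are $O(\epsilon\delta^{k-r})$. Let
$\Pi$ be its Taylor polynomial of order $k-1$ at the center of $\Sigma''$, with $\Pi=0$
if $k=0$. Then all derivatives of $f-\Pi$ of order $\leq k$ are
$O(\epsilon\delta^{k-r})$ on the cell.

On $\Sigma'$ these derivatives are rational functions of degree $O(d)$ with a common
denominator. By (\ref{point.lem}), a fixed grid of $O(d^4)$ points of $\Sigma'$
contains a point $\zeta$ at which all derivatives of $f-\Pi$ of order $\leq j$ are
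$O(\epsilon\delta^{k-r}d^{2(j-k)})$. On $\Sigma'$ we have
$$
f-\Pi=(x\circ\Phi-x)/(\tau\delta^r)-\Pi-P,
$$
and $\Pi$ is an affine function of the jet of $x\circ\Phi$ at the center of
$\Sigma''$. Now re-expand the Taylor polynomial at $\zeta$ around $Z=0$ and discard
constant terms.

We conclude that $\mathbf P$ lies within $O(\epsilon\delta^{k-r}d^{2(j-k)})$ of an
affine image of the set $\mathcal Y$ of (\ref{jets.prop}), taken with $H=x$ and $T=M$.
The affine map depends only on the points $\zeta$ in the various cells. For large $d$
there are at most $d^{3M}$ choices of these points.

{\it The volume estimate.} We have $\log d\leq(j/\Gamma)\log M$ and $L\leq2j/\Gamma$.
If the absolute constant $\Gamma$ is large enough then, for large $d$,
(\ref{jets.prop}) gives
$$
D\leq n/10\qtq{and}d^{3M}\Delta\leq M^{n/10}.
$$
By (\ref{volume.cor}), the set of $\mathbf P$ within $1/M$ of one of these affine
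images has volume at most
$$
M^{n/10}\bigl(5jM^{3/2}\bigr)^{n/5}(4/M)^n=\bigl(4(5j)^{1/5}M^{-3/5}\bigr)^n<1.
$$
Choose $\mathbf P$ outside this set. Then
$\epsilon\geq cM^{-1}\delta^{r-k}d^{-2(j-k)}\geq c'd^{-a}$, which proves
(\ref{lower.pf}.1).

{\it Passing to one diffeomorphism.} Suppose that $\ex(r,k)>a'>a$. The $C^r$
diffeomorphisms fixing $\bq$ form a Baire space, and it is covered by the closed sets
$$
\bigl\{\phi:\ E_k(\phi,d)\leq l\,d^{-a'}\mbox{ for all }d\geq l\bigr\},\qquad l=1,2,\dots.
$$
One of them has an interior point. By \cite[Thm.~4]{km}, it then contains a
neighborhood of some $\Phi'\in\aut(R,\bq)$. Composing on the right with $\Phi'^{-1}$
contradicts (\ref{lower.pf}.1). Hence $\ex(r,k)\leq a$.

If $k\geq\max(\Gamma,\sqrt r)$, take $j=k$. Then $a\leq4\Gamma(r-k)/(k+\sqrt r)$.
Otherwise take $j=k+\Gamma+\lceil\sqrt r\rceil$. Then $a$ is at most an absolute
multiple of $\sqrt r$. In this second range, $\sqrt r$ is in turn at most an absolute
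multiple of $(r-k)/(k+\sqrt r)$.\qed
\end{say}

\begin{say}[Proof of (\ref{analytic.thm}.2)]
We construct $\phi$ at random. Fix a point $z_0$ in the domain of the birational
coordinates. Choose affine functions $x_1,x_2$ on $\r^N$ that vanish at $z_0$, are
local coordinates on $R$ there, and are bounded by 1 on $R_{\sigma_0}$. Choose an
analytic vector field $V$ that vanishes on $\bq$, and a coordinate function $H$ of
$\r^N$, such that $V(H)(z_0)\neq0$. With $\varpi$ the retraction onto $R$, set
$$
F=\sum_\alpha c_\alpha\tau^{|\alpha|+1}x_1^{\alpha_1}x_2^{\alpha_2},\qquad
\phi(z)=\varpi\bigl(z+F(z)V(z)\bigr).
$$
Here the $c_\alpha$ are independent and uniformly distributed in $[-1,1]$. For small
$\tau>0$, all these $\phi$ are analytic elements of $\diff(R,\bq)$. They are
holomorphic and uniformly bounded on a fixed complex neighborhood of $R$.

Fix analytic coordinates near $z_0$ and a small square $\Sigma$ around $z_0$. For
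$\zeta\in\Sigma$, let $\mathbf a(\zeta)\in\r^n$ be the vector of Taylor coefficients
of $H\circ\phi$ at $\zeta$ whose order lies in $(j/2,j]$. For large $j$ we have
$j^2/4\leq n\leq j^2$ and $\mathbf a(\zeta)\in[-C^j,C^j]^n$.

The distribution of $\mathbf a(\zeta)$ has density $\leq C^{j^3}$. Indeed, fix the
$c_\alpha$ with $|\alpha|>j$. The $j$-jet of $F$ at $\zeta$, in the coordinates
$x_1,x_2$, is a triangular affine function of the other $c_\alpha$, with diagonal
entries $\tau^{|\alpha|+1}$. The derivative of $H\circ\phi$ with respect to the value
of $F$ is bounded away from 0 on $\Sigma$. So the $j$-jet of $H\circ\phi$ is an
injective, block triangular function of the $j$-jet of $F$, and the block of order $i$
has determinant at least $C^{-(i+1)^2}$ in absolute value. This bounds the density of
the whole $j$-jet. Integrating out the coefficients of order $\leq j/2$, which are
bounded by $C^j$, proves the assertion.

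Apply (\ref{jets.prop}) with $M=1$, $T=j$ and $d=j^{cj}$, and put $\theta=j^{-j/3}$.
Here $L=1+cj$. If $c$ is small and $j$ is large, then $D\leq n/10$ and
$\Delta\leq\theta^{-n/10}$. A change of coordinates at $\zeta$ acts linearly on jets.
So, by (\ref{volume.cor}), the probability that $\mathbf a(\zeta)$ is within $\theta$
of the corresponding vector for some $\Phi\in\aut(R)$ of degree $\leq d$ is at most
$$
C^{j^3}\theta^{7n/10}\leq e^{-j^3}.
$$
Let $\zeta$ run through a grid of mesh $d^{-3}$ in $\Sigma$ that contains $z_0$. It
has $O(j^{6cj})$ points. By the Borel--Cantelli lemma, almost every $\phi$ has the
following property for all large $j$.
\begin{itemize}
\item[$(*)$] If $\deg\Phi\leq j^{cj}$ then, at every grid point, $H\circ\Phi-H\circ\phi$
has a Taylor coefficient of order in $(j/2,j]$ and of absolute value $>j^{-j/3}$.
\end{itemize}
Choose $\phi$ so that $(*)$ holds both in a chart of the atlas and in the birational
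coordinates.

If $\|\Phi-\phi\|_j\leq1$, the Taylor coefficients of order $i\in(j/2,j]$ in the first
chart are at most $2^i/i!<j^{-j/3}$. Thus $E_j(\phi,j^{cj})\geq1$.

Next suppose that $\deg\Phi\leq d=j^{cj}$ and $\|\Phi-\phi\|_0\leq d^{-5j}$, and use the
birational coordinates. On a fixed complex neighborhood of $\Sigma$, the function
$H\circ\phi$ is within $d^{-5j}$ of its Taylor polynomial of some degree
$O(j\log d)\leq d$. The difference between $H\circ\Phi$ and this polynomial is a
rational function of degree $O(d)$. By (\ref{point.lem}), at some grid point all Taylor
coefficients of $H\circ\Phi-H\circ\phi$ of order $\leq j$ are at most
$Cd^{-5j}(Cd^2)^j<j^{-j/3}$. This contradicts $(*)$, so $E_0(\phi,d)\geq d^{-5j}$.

For an arbitrary large $d$, take the least $j$ with $j^{cj}\geq d$. Then
$j^{cj}\leq d^2$ and $j=O(\log d/\log\log d)$. Hence $E_0(\phi,d)\geq d^{-10j}$, as
required.\qed
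\end{say}

\begin{thebibliography}{BCM15}

\bibitem[AC02]{ac} M.~Alberich-Carrami\~nana, \emph{Geometry of the plane Cremona
maps}, Lecture Notes in Math. 1769, Springer, 2002.

\bibitem[AL92]{al} E.~Anders\'en and L.~Lempert, \emph{On the group of holomorphic
automorphisms of $\c^n$}, Invent. Math. \textbf{110} (1992), 371--388.

\bibitem[BCM15]{bcm} C.~Bisi, A.~Calabri and M.~Mella, \emph{On plane Cremona
transformations of fixed degree}, J. Geom. Anal. \textbf{25} (2015), 1108--1131.

\bibitem[BF19]{bf} J.~Blanc and J.-P.~Furter, \emph{Length in the Cremona group},
Ann. H. Lebesgue \textbf{2} (2019), 187--257.

\bibitem[BH07]{bh} I.~Biswas and J.~Huisman, \emph{Rational real algebraic models of
topological surfaces}, Doc. Math. \textbf{12} (2007), 549--567.

\bibitem[BM11]{bm} J.~Blanc and F.~Mangolte, \emph{Geometrically rational real conic
bundles and very transitive actions}, Compos. Math. \textbf{147} (2011), 161--187.

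\bibitem[BT22]{bt} P.~Berger and D.~Turaev, \emph{Generators of groups of Hamiltonian
maps}, arXiv:2210.14710.

\bibitem[Chi89]{chirka} E.~M.~Chirka, \emph{Complex analytic sets}, Kluwer, 1989.

\bibitem[HM09]{hm} J.~Huisman and F.~Mangolte, \emph{The group of automorphisms of a
real rational surface is $n$-transitive}, Bull. Lond. Math. Soc. \textbf{41} (2009),
563--568.

\bibitem[KK08]{kk} S.~Kaliman and F.~Kutzschebauch, \emph{Criteria for the density
property of complex manifolds}, Invent. Math. \textbf{172} (2008), 71--87.

\bibitem[KM09]{km} J.~Koll\'ar and F.~Mangolte, \emph{Cremona transformations and
diffeomorphisms of surfaces}, Adv. Math. \textbf{222} (2009), 44--61.

\bibitem[Kol57]{kolm} A.~N.~Kolmogorov, \emph{On the representation of continuous
functions of many variables by superposition of continuous functions of one variable
and addition}, Dokl. Akad. Nauk SSSR \textbf{114} (1957), 953--956.

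\bibitem[Luk77]{luk} A.~M.~Lukacki{\u\i}, \emph{The structure of Lie algebras of
spherical vector fields and the diffeomorphism groups of $S^n$ and $\r\p^n$}, Sibirsk.
Mat. Zh. \textbf{18} (1977), 161--173.

\bibitem[Suz90]{suz} M.~Suzuki, \emph{Fractal decomposition of exponential operators
with applications to many-body theories and Monte Carlo simulations}, Phys. Lett. A
\textbf{146} (1990), 319--323.

\bibitem[Tur03]{tur} D.~Turaev, \emph{Polynomial approximations of symplectic dynamics
and richness of chaos in non-hyperbolic area-preserving maps}, Nonlinearity
\textbf{16} (2003), 123--135.

\bibitem[Vit04]{vit} A.~G.~Vitushkin, \emph{On Hilbert's thirteenth problem and related
questions}, Russian Math. Surveys \textbf{59} (2004), 11--25.

\bibitem[Yos90]{yos} H.~Yoshida, \emph{Construction of higher order symplectic
integrators}, Phys. Lett. A \textbf{150} (1990), 262--268.

\bibitem[Zeh75]{zeh} E.~Zehnder, \emph{Generalized implicit function theorems with
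applications to some small divisor problems, I}, Comm. Pure Appl. Math. \textbf{28}
(1975), 91--140.

\end{thebibliography}

\end{document}
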